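\documentclass[11pt,a4paper]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}{Example}
\DeclareMathOperator{\Span}{span}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cF}{\mathcal F}
\newcommand{\gab}{\mathscr G}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Converse density theorems for irregular Gabor frames}
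\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The density theorem gives necessary conditions on a set of time-frequency shifts for a Gabor system to be a frame or a Riesz sequence. For the Gaussian in one variable these conditions are sufficient, while in several variables no amount of density is. We show that they become sufficient once the points may be moved by an arbitrarily small distance. Let $g\in L^2(\R^n)$ be any nonzero window with exponential decay in time and frequency. A relatively separated set in $\R^{2n}$ is a uniform limit of sets on which $g$ generates a frame if, and only if, its lower Beurling density exceeds one. It is a uniform limit of sets on which $g$ generates a Riesz sequence if, and only if, its upper density is less than one. We prove the same converse for weighted Fock spaces in several variables and for Landau's theorem on band-limited functions.
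\end{abstract}

\section{Introduction}

For a point $\nu=(x,\omega)$ of the phase space $\R^{2n}$, let $\pi(\nu)$ be the time-frequency shift
\[
\pi(\nu):L^2(\R^n)\to L^2(\R^n),\qquad \pi(\nu)f(t)=e^{2\pi i\omega\cdot t}f(t-x).
\]
A window $g\in L^2(\R^n)$ and a family of points $\Lambda=\{\lambda_i\}_{i\in I}$ in $\R^{2n}$ determine the Gabor system
\[
\gab(g,\Lambda)=\{\pi(\lambda_i)g\}_{i\in I}.
\]
It is a \emph{frame} if $\sum_i|\ip{f}{\pi(\lambda_i)g}|^2\asymp\norm f^2$ for $f\in L^2(\R^n)$, and a \emph{Riesz sequence} if $\norm{\sum_ic_i\pi(\lambda_i)g}^2\asymp\sum_i|c_i|^2$ for finite sequences $c$. No group structure is imposed on $\Lambda$. We only assume that it is \emph{relatively separated}, meaning that the number of its points in a unit ball is uniformly bounded.

Density theorems restrict the families $\Lambda$ for which these properties can hold. For closed subgroups of the phase space of a locally compact abelian group they were proved by Jakobsen and Lemvig \cite{JL}. For arbitrary families in $\R^{2n}$ they go back to Ramanathan and Steger \cite{RS}, see also \cite{CDH}, and are modeled on Landau's theorem \cite{La}. They are expressed by the lower and upper Beurling densities $D^\pm(\Lambda)$. For windows in the Feichtinger algebra $S_0(\R^n)$ the final form is due to Gr\"ochenig, Ortega-Cerd\`a and Romero \cite{GOR}:
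\begin{equation}\label{eq:necessary}
\begin{aligned}
\gab(g,\Lambda)\text{ is a frame}&\ \Longrightarrow\ D^-(\Lambda)>1,\\
\gab(g,\Lambda)\text{ is a Riesz sequence}&\ \Longrightarrow\ D^+(\Lambda)<1.
\end{aligned}
\end{equation}

Our subject is the converse. For the Gaussian, $n=1$, and separated $\Lambda$, both implications can be reversed, by the theorem of Lyubarskii, Seip and Wallst\'en \cite{Ly,Se,SW}. This is exceptional. For $n\ge2$ the Gaussian fails to generate a frame on lattices of arbitrarily large density, see \cite{GL} and Example~\ref{ex:sharp}. There are even lattices of density greater than one on which no window in $S_0$ generates a frame \cite{DLT,CP}.

We prove that, for well localized windows, every obstruction other than density disappears under an arbitrarily small displacement of the points. Call $g$ \emph{exponentially localized} if $g\ne0$ and
\[
|g(t)|+|\hat g(t)|\le Ce^{-c|t|},\qquad t\in\R^n,
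\]
for some $C,c>0$. Gaussians, Hermite functions, the hyperbolic secant, and nonzero finite linear combinations of their time-frequency shifts are examples. For $v\in\ell^\infty(I,\R^{2n})$ put $\Lambda+v=\{\lambda_i+v_i\}_{i\in I}$. For every $n$, every exponentially localized $g$, and every relatively separated $\Lambda$, the following holds.
\begin{enumerate}[(a)]
\item $D^-(\Lambda)>1$ if, and only if, $\gab(g,\Lambda+v)$ is a frame for displacements $v$ of arbitrarily small supremum norm. The displacements giving a frame then form an open and dense subset of $\ell^\infty$.
\item The same is true with $D^+(\Lambda)<1$ and Riesz sequences.
\end{enumerate}
The decay condition is sharp, since (a) is false if $e^{-c|t|}$ is replaced by $e^{-c|t|^\theta}$ with any $\theta<1$. Both statements come from one result on reproducing kernels, Theorem~\ref{thm:main}, which has two further consequences.
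\begin{enumerate}[(a)]\setcounter{enumi}{2}
\item In Fock spaces on $\C^n$ with a general plurisubharmonic weight, the necessary density conditions for sampling and interpolation of \cite{Li,GHOR} are sufficient in the same sense.
\item Every relatively separated $\Lambda$ in $\R^d$ has arbitrarily small displacements that are sampling for all compact spectra of measure less than $D^-(\Lambda)$ and interpolating for all bounded open spectra of measure greater than $D^+(\Lambda)$.
\end{enumerate}
These results identify the uniform closure of the class of frame sets. They do not decide the frame property of an individual unperturbed set, which, as noted, is not a matter of density.

Earlier converses rely on one complex variable, on the structure of $\Lambda$, or on the freedom to construct $\Lambda$ or $g$. The theorem of Lyubarskii, Seip and Wallst\'en extends to weighted Fock spaces on $\C$ \cite{BO,OS}. For lattices in the plane, the frame sets of totally positive and polynomial-Gaussian windows have recently been determined, wholly or in large part \cite{DGLST,FP,Le}. In higher dimensions Luef and Wang \cite{LW} showed that the Gaussian generates a frame on almost every lattice of density greater than $n^n/n!$. Bekka \cite{Be} showed that every lattice of density at least one carries some frame window in $L^2$. Liu, Ma and Zheng \cite{LMZ} construct Schwartz windows on a class of Delone sets, for a modified notion of frame. For a given window or weight, some frame sets of nearly critical density are produced in \cite{BCL,GHOR}. The closest result to ours is the theorem of Olevskii and Ulanovskii \cite{OU} that suitable small perturbations of the integers are universal sampling sets; Matei and Meyer \cite{MM} found the same property for simple quasicrystals. Statement (d) extends this phenomenon to arbitrary point sets.

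The proof has three parts. In a cube of side $R$ we choose one point near each $\lambda_i$ so as to maximize a determinant. A quantitative version of Rado's theorem on independent transversals bounds the resulting condition number by $\exp(O(\log^2R))$. Its hypothesis follows from the density condition by unique continuation and a trace estimate of Landau's type. Next, we make this choice in a weighted norm, in the manner of Combes and Thomas \cite{CT}, so that distant points have an influence of size at most $\exp(-cR^\theta)$. Finally, overlapping cubes are treated in finitely many rounds with decreasing displacements, a device taken from Donaldson \cite{Do}. Determinant maximization is familiar in sampling theory through Fekete points, see \cite{GHOR}. The shortest-cycle argument in Lemma~\ref{le:potential} is adapted from work of Brown, Laddha, Pittu, Singh and Tetali \cite{BLPST} on approximation algorithms.

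Section~\ref{sec:kernels} describes the setting. Section~\ref{sec:frame} contains the finite-dimensional selection theorem, and Section~\ref{sec:weights} three lemmas on weighted kernels. The general converse density theorem is proved in Section~\ref{sec:density}, and (a)--(d) are deduced in Section~\ref{sec:appl}. Appendix~\ref{sec:app} checks that the three classical examples fit the setting.

\section{Analytic kernels and Beurling densities}\label{sec:kernels}

We write $B(x,r)$ for the closed ball in $\R^d$, $B_r=B(0,r)$, $|E|$ for Lebesgue measure, and $\#A$ for cardinality. The orthogonal projection onto a subspace $W$ is $P_W$. Point families $\Lambda=\{\lambda_i\}_{i\in I}$ may have repetitions, and $n_\Lambda(E)=\#\{i:\lambda_i\in E\}$. Thus $\Lambda$ is relatively separated if $\sup_xn_\Lambda(B(x,1))<\infty$.

The following definition combines off-diagonal decay with real analyticity. Only absolute values occur in it, so the phase factors of time-frequency analysis cause no difficulty.

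\begin{definition}\label{def:kernel}
A continuous map $x\mapsto k_x$ from $\R^d$ to $L^2(\R^d)$ with $\inf_x\norm{k_x}>0$ is an \emph{analytic kernel} if there are $a>0$ and $0<\theta\le1$ with the following property. For every $r\ge1$ there are $C_r,\rho_r>0$ such that, for all $y\in\R^d$ and $u\in L^2(\R^d)$, some holomorphic function $F$ on $U_r=\{\zeta\in\C^d:\dist(\zeta,B_r)<\rho_r\}$ satisfies
\begin{gather*}
\sup_{U_r}|F|\le C_r\norm{u\,e^{-2a|\cdot-y|^\theta}},\\
C_r^{-1}|F(x)|\le|\ip u{k_{y+x}}|\le C_r|F(x)|\qquad\text{for }x\in B_r.
\end{gather*}
The kernel is \emph{contractive} if $\int|\ip u{k_x}|^2\,dx\le\norm u^2$ for all $u\in L^2(\R^d)$.
\end{definition}

Taking $x=0$ and using duality, we see that
\begin{equation}\label{eq:decay}
\sup_y\norm{k_y\,e^{2a|\cdot-y|^\theta}}<\infty .
\end{equation}
In particular $\norm{k_x}\asymp1$, and
\[
\cH_k=\{u\in L^2(\R^d):u(x)=\ip u{k_x}\text{ for a.e. }x\}
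\]
is a closed subspace. We identify its elements with their continuous representatives. A relatively separated family $\Lambda$ is \emph{sampling} for $k$ if $\sum_i|u(\lambda_i)|^2\ge A\norm u^2$ for all $u\in\cH_k$ and some $A>0$. It is \emph{interpolating} for $k$ if $\norm{\sum_ic_ik_{\lambda_i}}^2\ge A\sum_i|c_i|^2$ for all finite sequences $c$ and some $A>0$. In either case $A$ is called a \emph{lower bound}. The matching upper bounds always hold, by Lemma~\ref{le:local} below.

As in \cite{FGHKR}, densities are measured against the diagonal of the kernel. Put $\kappa(E)=\int_E\norm{k_x}^2\,dx$ and
\[
D_k^-(\Lambda)=\liminf_{r\to\infty}\,\inf_x\frac{n_\Lambda(B(x,r))}{\kappa(B(x,r))},\qquad
D_k^+(\Lambda)=\limsup_{r\to\infty}\,\sup_x\frac{n_\Lambda(B(x,r))}{\kappa(B(x,r))}.
\]
With Lebesgue measure in place of $\kappa$ these are the Beurling densities $D^\pm(\Lambda)$. A bounded displacement of a relatively separated family changes $n_\Lambda(B(x,r))$ by $O(r^{d-1})$. It therefore preserves relative separation and all these densities.

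\begin{proposition}\label{pr:examples}
Each of the following is a contractive analytic kernel.
\begin{enumerate}[(i)]
\item Let $g\in L^2(\R^n)$ be exponentially localized with $\norm g=1$, and let $\cV_gf(\nu)=\ip f{\pi(\nu)g}$ be the short-time Fourier transform. Take $d=2n$ and $k_\nu=\cV_g\pi(\nu)g$. Here $g\in S_0(\R^n)$.
\item Let $\phi\in C^\infty(\C^n)$ be real, and suppose that the eigenvalues of $(\partial_j\bar\partial_l\phi)$ lie between two positive constants. Let $\cF_\phi$ be the space of entire functions $f$ with $fe^{-\phi}\in L^2$, with reproducing kernel $K_\phi$. Take $d=2n$ and $k_z(w)=K_\phi(w,z)e^{-\phi(w)-\phi(z)}$.
\item Let $\chi\in C_c^\infty(\R^d)$ be nonzero with $0\le\chi\le1$, and suppose that its inverse Fourier transform $\psi$ satisfies $|\psi(x)|\le Ce^{-c|x|^{1/2}}$. Take $k_x=\psi(\cdot-x)$.
\end{enumerate}
\end{proposition}

The proof is in Appendix~\ref{sec:app}.

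\section{Frame theory}\label{sec:frame}

In this section we select one vector from each of finitely many sets so as to obtain a frame or a Riesz sequence with a controlled bound. The qualitative problem is solved by Rado's theorem \cite{Ra}: \emph{given finite subsets $Y_1,\dots,Y_q$ of a vector space, there are linearly independent vectors $x_i\in Y_i$ if, and only if, $\dim\Span\bigcup_{i\in J}Y_i\ge\#J$ for every set $J$ of indices.} We first examine a selection of maximal volume.

\begin{lemma}\label{le:potential}
Let $Y_1,\dots,Y_q$ be finite subsets of a $q$-dimensional Hilbert space. Suppose that the vectors $x_i\in Y_i$ maximize $|\det(x_1,\dots,x_q)|$ and that the maximum is positive. Let $h_1,\dots,h_q$ be the dual basis. Then there are $p_1,\dots,p_q>0$ such that
\begin{equation}\label{eq:potential}
|\ip y{h_j}|\le2q^4\,\frac{p_j}{p_i}\qquad\text{for all }i,j\text{ and all }y\in Y_i.
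\end{equation}
\end{lemma}

\begin{proof}
Put $a_{ij}=\max_{y\in Y_i}|\ip y{h_j}|$. We claim that
\begin{equation}\label{eq:cycle}
a_{i_1i_2}a_{i_2i_3}\cdots a_{i_\ell i_1}\le(2\ell^4)^\ell\qquad\text{for distinct }i_1,\dots,i_\ell.
\end{equation}
Replacing $x_i$ by $y$ multiplies the determinant by $\ip y{h_i}$, so $a_{ii}\le1$ and the claim holds for $\ell=1$.

Suppose that it fails, and take a counterexample with $\ell\ge2$ minimal. Label its indices by $\Z/\ell\Z$ in cyclic order. Choose $y_i\in Y_i$ with $|\ip{y_i}{h_{i+1}}|=a_{i,i+1}$, and form the $\ell\times\ell$ matrix $S=(\ip{y_i}{h_j})$. Replacing these $\ell$ vectors $x_i$ by the $y_i$ multiplies the determinant by $\det S$. Hence $|\det S|\le1$.

Let $\gamma>2\ell^4$ be the geometric mean of the numbers $|S_{i,i+1}|$. Conjugation by a positive diagonal matrix changes neither $\det S$ nor products of entries along cycles. We may therefore assume that $|S_{i,i+1}|=\gamma$ for all $i$. For $1\le s<\ell$, the entry $S_{i,i+1-s}$ closes the cycle $i+1-s,\dots,i$, which has length $s$. By minimality, $|S_{i,i+1-s}|\gamma^{s-1}\le(2s^4)^s$. Thus
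\[
\gamma^{-1}|S_{i,i+1-s}|\le(s/\ell)^{4s}\le e^{-4s(\ell-s)/\ell}\le e^{-2\min(s,\ell-s)}.
\]
The sum of these numbers over $s$ is at most $2/(e^2-1)<1/2$. So $S=\gamma(U+E)$, where $U$ is a permutation matrix with unimodular weights and $E$ has norm at most $1/2$ on $\ell^\infty$. All eigenvalues of $I+U^{-1}E$ have modulus at least $1/2$. We get $|\det S|\ge(\gamma/2)^\ell>1$, a contradiction. This proves \eqref{eq:cycle}.

Give the edge $i\to j$ the weight $a_{ij}/(2q^4)$. Let $p_j$ be the supremum of the products of weights along walks ending at $j$, the empty walk having product one. By \eqref{eq:cycle}, deleting a cycle from a walk does not decrease its product. Hence $1\le p_j<\infty$. Extending walks by one edge gives $p_j\ge p_ia_{ij}/(2q^4)$, which is \eqref{eq:potential}.
\end{proof}

If Rado's condition holds in an approximate form and with room to spare, then the level sets of $p$ grow geometrically. So there are only logarithmically many of them.

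\begin{theorem}\label{thm:select}
Let $X_1,\dots,X_N$ be nonempty finite subsets of the unit ball of a Hilbert space $\cH$. Let $M\ge\max(2,\sum_i\#X_i)$, $\delta>0$ and $0<\eta\le1$, and put
\[
\Gamma_0=(2M^5/\eta)^{3+\log M/\log(1+\delta)}.
\]
Below, $A$ ranges over the subsets of $\{1,\dots,N\}$ and $W$ over the finite-dimensional subspaces of $\cH$.
\begin{enumerate}[(i)]
\item Suppose that $\dim\cH<\infty$ and that $(1+\delta)\dim W\le\#A$ whenever $\norm{P_Wy}\le\eta$ for all $y\in\bigcup_{i\notin A}X_i$. Then there are $x_i\in X_i$ with
\[
\norm f\le\Gamma_0\max_i|\ip f{x_i}|\qquad\text{for all }f\in\cH.
\]
\item Suppose that $\dim W\ge(1+\delta)\#A$ whenever $\dist(y,W)\le\eta$ for all $y\in\bigcup_{i\in A}X_i$. Then there are $x_i\in X_i$ with
\[
\max_i|c_i|\le\Gamma_0\Big\lVert\sum_ic_ix_i\Big\rVert\qquad\text{for all }c\in\C^N.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Put $\Theta=2M^4$, $L=M\Theta/\eta$ and $s_0=\lfloor\log M/\log(1+\delta)\rfloor+1$. Then $(1+\delta)^{s_0}>M$ and $L^{s_0+2}\le\Gamma_0$.

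(i) Taking $W=\cH$ and $A=\{1,\dots,N\}$ shows that $N'=N-\dim\cH\ge0$. In the $N$-dimensional space $\cH\oplus\C^{N'}$, let $Y_i$ be the union of $X_i$ and the standard basis of $\C^{N'}$. For a nonempty index set $J$, the orthogonal complement of $\bigcup_{i\in J}Y_i$ lies in $\cH$. By hypothesis its dimension is at most $N-\#J$. So Rado's condition holds, and Lemma~\ref{le:potential} provides $x_i$, $h_i$ and $p_i$. Normalize $\max_ip_i=1$.

The basis $\{x_i\}$ consists of a basis $\{x_j\}_{j\in J_0}$ of $\cH$ and the standard basis of $\C^{N'}$. Hence $h_j\in\cH$ for $j\in J_0$. For $j\notin J_0$ the vector $x_j$ belongs to every $Y_i$, so \eqref{eq:potential} gives $p_j\ge\Theta^{-1}$. Therefore the sets
\[
A_s=\{j:p_j<\Theta^{-1}L^{-s}\},\qquad s=0,1,\dots,
\]
are contained in $J_0$. If $j\in A_{s+1}$, $i\notin A_s$ and $y\in X_i$, then $|\ip y{h_j}|\le\Theta/L=\eta/M$. Each $f$ in $W=\Span\{h_j:j\in A_{s+1}\}$ equals $\sum_{j\in A_{s+1}}\ip f{x_j}h_j$, so $|\ip fy|\le\eta\norm f$ for these $y$. The hypothesis yields $(1+\delta)\#A_{s+1}\le\#A_s$.

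It follows that $A_{s_0}=\emptyset$. Thus $|\ip y{h_j}|\le\Theta^2L^{s_0}$ for all $j$ and all $y\in\bigcup_iX_i$. For $j\in J_0$, the hypothesis with $A=\emptyset$ and $W=\C h_j$ shows that one of these $y$ has $|\ip y{h_j}|>\eta\norm{h_j}$. Hence $\norm{h_j}\le\Theta^2L^{s_0}/\eta$. Expanding $f\in\cH$ in the basis $\{h_j\}_{j\in J_0}$ gives $\norm f\le L^{s_0+2}\max_{j\in J_0}|\ip f{x_j}|$. For $i\notin J_0$ we replace $x_i$ by any element of $X_i$.

(ii) Let $q\le M$ be the dimension of $\cH'=\Span\bigcup_iX_i$. By hypothesis the $X_i$ satisfy Rado's condition and $q>N$. Put $Y_i=X_i$ for $i\le N$, and let $Y_i$ be a fixed orthonormal basis of $\cH'$ for $N<i\le q$. Rado's condition still holds. Take $x_i$, $h_i$ and $p_i$ from Lemma~\ref{le:potential}, normalized by $\max_{i>N}p_i=1$. Applying \eqref{eq:potential} to the orthonormal basis gives $\norm{h_j}\le M\Theta p_j\le Lp_j$.

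The sets $A_s=\{i:p_i>L^s\}$, $s\ge0$, are contained in $\{1,\dots,N\}$. Let $i\in A_{s+1}$ and $y\in X_i$. In the expansion $y=\sum_j\ip y{h_j}x_j$, the coefficients with $j\notin A_s$ have modulus at most $\eta/M$. So $y$ is within $\eta$ of $\Span\{x_j:j\in A_s\}$, and the hypothesis gives $\#A_s\ge(1+\delta)\#A_{s+1}$. Hence $A_{s_0}=\emptyset$ and $\norm{h_j}\le L^{s_0+1}$ for all $j$. Since $c_j=\ip{\sum_ic_ix_i}{h_j}$, the assertion follows.
\end{proof}

\section{Weighted kernels}\label{sec:weights}

Fix an analytic kernel $k$ with parameters $a$ and $\theta$, and define the local norms
\[
[u]_y=\norm{u\,e^{-a|\cdot-y|^\theta}}\le\norm u .
\]
For a relatively separated $\Lambda$ there is a constant $C_\Lambda$ such that
\begin{equation}\label{eq:sum}
\sum_i[u]_{z_i}^2\le C_\Lambda\norm u^2\qquad\text{whenever }|z_i-\lambda_i|\le1\text{ for all }i.
\end{equation}
Let $0\le\tau\le a$. We call $b:\R^d\to\R$ a \emph{$\tau$-weight} if $|b(x)-b(y)|\le\tau|x-y|^\theta$ for all $x,y$, and we then put
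\[
k^b_x(t)=e^{b(x)-b(t)}k_x(t).
\]

Let $u\in L^2$ have compact support, and apply Definition~\ref{def:kernel} to $u'=e^{b(y)-b}u$. We have $\norm{u'e^{-2a|\cdot-y|^\theta}}\le[u]_y$ and $\ip u{k^b_{y+x}}=e^{b(y+x)-b(y)}\ip{u'}{k_{y+x}}$. So there is a holomorphic $F$ on $U_r$ with
\begin{equation}\label{eq:F}
\sup_{U_r}|F|\le C[u]_y,\qquad C^{-1}|F(x)|\le|\ip u{k^b_{y+x}}|\le C|F(x)|\quad(x\in B_r),
\end{equation}
where $C\ge1$ depends only on $k$ and $r$.

\subsection{Three key lemmas}

In these lemmas $b$ is an arbitrary $\tau$-weight with $\tau\le a$. The constant $C_0\ge1$ depends only on $k$.

\begin{lemma}\label{le:local}
For all $y\in\R^d$ and $u\in L^2$ we have $|\ip u{k^b_y}|\le C_0[u]_y$ and $\norm{k_y^b-k_y}\le C_0\tau$. In particular $\norm{k_y^b}\le C_0$, and for $z_i$ as in \eqref{eq:sum} the family $\{k^b_{z_i}\}$ is a Bessel family with bound $C_0^2C_\Lambda$.
\end{lemma}

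\begin{proof}
Put $s=|t-y|^\theta$. Then $e^{b(y)-b(t)}\le e^{as}$ and, by convexity, $|e^{b(y)-b(t)}-1|\le e^{\tau s}-1\le(\tau/a)e^{as}$. Now use \eqref{eq:decay} and \eqref{eq:sum}.
\end{proof}

\begin{lemma}\label{le:move}
If $|z-z'|\le1$, then $k_z^b=\alpha k_{z'}^b+e$, where $|\alpha|\le C_0$ and $|\ip ue|\le C_0|z-z'|\,[u]_z$ for all $u\in L^2$.
\end{lemma}

\begin{proof}
Use \eqref{eq:F} with $y=z$ and $r=1$. Cauchy's estimate for the gradient of $F$ gives
\[
|\ip u{k_z^b}|\le C_0|\ip u{k_{z'}^b}|+C_0|z-z'|\,[u]_z,
\]
first for compactly supported $u$ and then, by density, for all $u$. By the Hahn--Banach theorem, the functional $(\ip u{k^b_{z'}},u)\mapsto\ip u{k_z^b}$ extends to a functional on $\C\times L^2$ dominated by the seminorm $(\xi,u)\mapsto C_0|\xi|+C_0|z-z'|[u]_z$. Write the extension as $\bar\alpha\xi+\ip ue$.
\end{proof}

The third lemma says that finitely many values near one point control a large ball, at a cost polynomial in their spacing.

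\begin{lemma}\label{le:propagate}
Let $r\ge1$ and $\beta>0$. There are $m\ge1$, $t_0\in(0,1)$ and a nonempty finite set $G\subset B_1$, depending only on $k$, $r$ and $\beta$, such that
\[
\sup_{x\in B(y,r)}|\ip u{k_x^b}|\le t^{-m}\max_{z\in y+tG}|\ip u{k_z^b}|+\beta\,[u]_y
\]
for all $0<t\le t_0$, $y\in\R^d$ and $u\in L^2$.
\end{lemma}

\begin{proof}
Let $C$ be as in \eqref{eq:F}, and let $\mathcal B$ be the set of holomorphic functions on $U_r$ bounded by one. By Montel's theorem, the set $\mathcal B'$ of those $F\in\mathcal B$ with $\sup_{B_r}|F|\ge\beta/C^2$ is compact. It does not contain $0$, and $U_r$ is connected. So there are $l$ and $c>0$ such that each $F\in\mathcal B'$ has a Taylor coefficient at $0$ of order at most $l$ and modulus at least $c$.

Choose a finite $G\subset B_1$ on which no nonzero polynomial of degree at most $l$ vanishes identically. Let $p$ be the Taylor polynomial of degree $l$ of $F\in\mathcal B'$. For $t\le1$ the polynomial $p(t\,\cdot)$ has a coefficient of modulus at least $ct^l$. By equivalence of norms, $\max_{tG}|p|\ge c't^l$. For small $t$, Cauchy's estimates give $|F-p|\le C't^{l+1}$ on $B_t$. Hence $\max_{tG}|F|\ge t^{l+1}$ for all $F\in\mathcal B'$ and $t\le t_0$, where we may take $t_0<C^{-2}$. Consequently
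\[
\sup_{B_r}|F|\le t^{-l-1}\max_{tG}|F|+\beta/C^2\qquad\text{for all }F\in\mathcal B.
\]
Apply this to $F/(C[u]_y)$ with $F$ from \eqref{eq:F}. This proves the lemma with $m=l+2$ for nonzero $u$ of compact support. The general case follows by density.
\end{proof}

\begin{corollary}\label{co:open}
Let $\Lambda$ be relatively separated. The set of $v\in\ell^\infty(I,\R^d)$ for which $\Lambda+v$ is sampling for $k$ is open. So is the set for which it is interpolating.
\end{corollary}

\begin{proof}
It suffices to treat a neighborhood of $v=0$. For $\norm v_\infty\le1$, Lemma~\ref{le:move} with $b=0$ gives $k_{\lambda_i}=\alpha_ik_{\lambda_i+v_i}+e_i$. By \eqref{eq:sum}, $\{e_i\}$ is a Bessel family with bound $C_0^2C_\Lambda\norm v_\infty^2$. For small $v$, either lower estimate therefore passes from $\{k_{\lambda_i}\}$ to $\{\alpha_ik_{\lambda_i+v_i}\}$. In the interpolating case this forces $\alpha_i\neq0$. Since $|\alpha_i|\le C_0$, the estimate passes on to $\{k_{\lambda_i+v_i}\}$.
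\end{proof}

\section{Density results}\label{sec:density}

\begin{theorem}\label{thm:main}
Let $k$ be an analytic kernel and $\Lambda$ a relatively separated family in $\R^d$.
\begin{enumerate}[(i)]
\item If $D_k^-(\Lambda)>1$, then for every $\eps>0$ there is a $v$ with $\norm v_\infty\le\eps$ such that $\Lambda+v$ is sampling for $k$.
\item If $k$ is contractive and $D_k^+(\Lambda)<1$, then for every $\eps>0$ there is a $v$ with $\norm v_\infty\le\eps$ such that $\Lambda+v$ is interpolating for $k$.
\end{enumerate}
In both cases, for all sufficiently small $\eps$, one can achieve the lower bound
\begin{equation}\label{eq:bound}
\exp\Big(-\big(\log\log\tfrac1\eps\big)^{3^d+1}\log\tfrac1\eps\Big).
\end{equation}
Moreover, the displacements for which $\Lambda+v$ is sampling, respectively interpolating, form an open and dense subset of $\ell^\infty(I,\R^d)$.
\end{theorem}

We treat the two cases together, and begin by fixing constants. Choose $\delta>0$ and $r_0\ge1$ such that, for all $x\in\R^d$,
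\begin{align}
n_\Lambda(B(x,r_0))&\ge(1+2\delta)\,\kappa(B(x,r_0))&&\text{in case (i)},\label{eq:dens1}\\
(1+2\delta)\,n_\Lambda(B(x,r_0))&\le\kappa(B(x,r_0))&&\text{in case (ii)}.\label{eq:dens2}
\end{align}
Put $r=2r_0+1$ and $C_1=1+2|B_r|(1+C_\Lambda)$. Choose $\beta\in(0,1)$ so small that
\begin{equation}\label{eq:beta}
(1+\delta)(1+\beta)^2\le(1+2\delta)(1-C_1\beta^2),\qquad 9\beta^2|B_r|\le\delta.
\end{equation}
Take $m$, $t_0$ and $G$ from Lemma~\ref{le:propagate}. By Lemma~\ref{le:local} we can fix $\tau\in(0,a]$ such that every $\tau$-weight $b$ satisfies
\begin{equation}\label{eq:tau}
\norm{k_x^b-k_x}\le\beta\min(1,\norm{k_x})\qquad\text{for all }x.
\end{equation}
From now on, constants may depend on these data but on nothing else.

\subsection{The problem in one cube}

For $R\ge1$, tile $\R^d$ by the cubes $Q=R(p+[0,1)^d)$, $p\in\Z^d$. Let $Q^*$ be the union of $Q$ and its $3^d-1$ neighbors, and put
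\[
I_Q=\{i:\lambda_i\in Q^*\},\qquad\Omega_Q=\{x:\dist(x,Q)<R/2\},\qquad w_Q(x)=\tau\dist(x,Q)^\theta.
\]
Both $w_Q$ and $-w_Q$ are $\tau$-weights.

In case (i) we use $b=-w_Q$ and the closed subspace $\cH^b=\{u\in L^2:u(x)=\ip u{k_x^b}\text{ a.e.}\}$. We call a family $\{z_i\}_{i\in I_Q}$ \emph{$\Gamma$-good for $Q$} if
\begin{equation}\label{eq:good1}
\norm u\le\Gamma\Big(\max_{i\in I_Q}|\ip u{k^b_{z_i}}|+\norm u_{L^2(\R^d\setminus\Omega_Q)}\Big)\qquad\text{for all }u\in\cH^b.
\end{equation}
In case (ii) we use $b=w_Q$, and call the family \emph{$\Gamma$-good for $Q$} if
\begin{equation}\label{eq:good2}
\max_{i\in I_Q}|c_i|\le\Gamma\Big\lVert\sum_{i\in I_Q}c_ik_{z_i}^b\Big\rVert\qquad\text{for all }c.
\end{equation}

\begin{proposition}\label{pr:cube}
There are constants $R_0\ge3$ and $C_2\ge2$ with the following property. Let $R\ge R_0$, $\sigma=C_2\log R$ and $0<t\le1/R$. Let $Q$ be a cube of the tiling, and let $|y_i-\lambda_i|\le1$ for $i\in I_Q$. Then there are points $z_i\in B(y_i,t)$, $i\in I_Q$, such that every family $\{z_i'\}$ with $|z_i'-z_i|\le2t^\sigma$ is $t^{-\sigma}$-good for $Q$.
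\end{proposition}

\begin{proof}
Take $R_0\ge\max(4r_0,1/t_0)$, and let $N=\#I_Q\le CR^d$. If $N=0$ we are in case (ii), by \eqref{eq:dens1}, and there is nothing to prove. Otherwise put
\[
\eta=\frac{\beta t^m}{C_0N},\qquad M=2N\,\#G,
\]
and let $\Gamma_0$ be as in Theorem~\ref{thm:select}. Since $R\le1/t$, we have $2M^5/\eta\le t^{-C}$, and so $\Gamma_0\le t^{-C\log R}$. We can therefore fix $C_2$ such that
\begin{equation}\label{eq:sigma}
t^{-\sigma}\ge4C_0^2N\Gamma_0/\beta .
\end{equation}
In particular $C_0N\Gamma_0\cdot2t^\sigma\le1/2$.

\emph{Case (i).} The quadratic form $\int_{\Omega_Q}|u|^2$ defines a positive contraction on $\cH^b$. Its trace is at most $\int_{\Omega_Q}\norm{k_x^b}^2\,dx<\infty$. Let $V$ be the finite-dimensional span of its eigenvectors with eigenvalue at least $1-\beta^2$. Then
\begin{align}
\norm u_{L^2(\R^d\setminus\Omega_Q)}&\le\beta\norm u&&\text{for }u\in V,\label{eq:V1}\\
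\beta\norm{u-P_Vu}&\le\norm u_{L^2(\R^d\setminus\Omega_Q)}&&\text{for }u\in\cH^b.\label{eq:V2}
\end{align}
We check the hypothesis of Theorem~\ref{thm:select}(i) for the space $V$ and the sets
\[
X_i=\{C_0^{-1}P_Vk_z^b:z\in y_i+tG\},\qquad i\in I_Q.
\]
Let $A\subset I_Q$ and $W\subset V$ be as in that hypothesis, and put
\[
E=\Omega_Q\setminus\bigcup_{i\in I_Q\setminus A}B(\lambda_i,2r_0).
\]
Let $u\in W$ be a unit vector and $i\in I_Q\setminus A$. Then $|\ip u{k_z^b}|\le\beta t^m/N$ for $z\in y_i+tG$. By Lemma~\ref{le:propagate}, $|u|\le\beta/N+\beta[u]_{y_i}$ on $B(y_i,r)$, which contains $B(\lambda_i,2r_0)$. With \eqref{eq:V1} and \eqref{eq:sum} this gives
\[
\int_{\R^d\setminus E}|u|^2\le\beta^2+2\beta^2|B_r|\sum_{i\in I_Q}\big(N^{-2}+[u]_{y_i}^2\big)\le C_1\beta^2.
\]
Summing $\int_E|u|^2$ over an orthonormal basis of $W$ and using \eqref{eq:tau}, we obtain
\begin{equation}\label{eq:trace}
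(1-C_1\beta^2)\dim W\le\int_E\norm{P_Wk_x^b}^2\,dx\le(1+\beta)^2\kappa(E).
\end{equation}
Suppose that $x\in E+B_{r_0}$ and $\lambda_i\in B(x,r_0)$. Then $\lambda_i$ is within $2r_0$ of a point of $E$. Hence $\dist(\lambda_i,Q)<R$, so $i\in I_Q$, and then $i\in A$ by the definition of $E$. Integrating \eqref{eq:dens1} over $E+B_{r_0}$ thus gives
\[
|B_{r_0}|\,\#A\ge(1+2\delta)\int_{E+B_{r_0}}\kappa(B(x,r_0))\,dx\ge(1+2\delta)|B_{r_0}|\,\kappa(E).
\]
Together with \eqref{eq:trace} and \eqref{eq:beta}, this shows that $(1+\delta)\dim W\le\#A$.

Theorem~\ref{thm:select} now provides $z_i\in y_i+tG$ with $\norm f\le\Gamma_0\max_i|\ip f{k^b_{z_i}}|$ for $f\in V$. Let $|z_i'-z_i|\le2t^\sigma$. By Lemma~\ref{le:move} and \eqref{eq:sigma},
\[
\norm f\le2C_0\Gamma_0\max_i|\ip f{k^b_{z_i'}}|\qquad\text{for }f\in V.
\]
For $u\in\cH^b$ we apply this to $f=P_Vu$ and get
\[
\norm u\le2C_0\Gamma_0\max_i|\ip u{k^b_{z_i'}}|+(1+2C_0^2\Gamma_0)\norm{u-P_Vu}.
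\]
By \eqref{eq:V2} and \eqref{eq:sigma}, the family $\{z_i'\}$ is $t^{-\sigma}$-good.

\emph{Case (ii).} We check the hypothesis of Theorem~\ref{thm:select}(ii) for $X_i=\{C_0^{-1}k_z^b:z\in y_i+tG\}$. Let $A$ and $W$ be as in that hypothesis, and put $E=\bigcup_{i\in A}B(\lambda_i,2r_0)$. If $u$ is a unit vector orthogonal to $W$, then $|\ip u{k_z^b}|\le\beta t^m$ for $z\in y_i+tG$ and $i\in A$. Lemma~\ref{le:propagate} gives $|\ip u{k_x^b}|\le2\beta$ for $x\in E$. By \eqref{eq:tau}, it follows that $\dist(k_x,W)\le3\beta$ on $E$. Contractivity, applied to an orthonormal basis of $W$, now yields
\[
\dim W\ge\int_E\norm{P_Wk_x}^2\,dx\ge\kappa(E)-9\beta^2|E|\ge\kappa(E)-\delta\,\#A.
\]
Integrating \eqref{eq:dens2} over $E'=\bigcup_{i\in A}B(\lambda_i,r_0)$ gives
\[
(1+2\delta)|B_{r_0}|\,\#A\le\int_{E'}\kappa(B(x,r_0))\,dx\le|B_{r_0}|\,\kappa(E).
\]
Hence $\dim W\ge(1+\delta)\#A$.

Theorem~\ref{thm:select} provides $z_i\in y_i+tG$ satisfying \eqref{eq:good2} with $\Gamma=\Gamma_0$. Let $|z_i'-z_i|\le2t^\sigma$, and write $k^b_{z_i}=\alpha_ik^b_{z_i'}+e_i$ as in Lemma~\ref{le:move}. By \eqref{eq:sigma}, $\Gamma_0\sum_i\norm{e_i}\le1/2$, so
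\[
\max_i|c_i|\le2\Gamma_0\Big\lVert\sum_ic_i\alpha_ik^b_{z_i'}\Big\rVert .
\]
Thus no $\alpha_i$ vanishes. Since $|\alpha_i|\le C_0$, the family $\{z_i'\}$ is $2C_0\Gamma_0$-good, and hence $t^{-\sigma}$-good.
\end{proof}

\subsection{From cubes to the whole space}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $\eps$ is small. Put
\[
R=(\log\tfrac1\eps)^{2/\theta},\qquad\sigma=C_2\log R,\qquad t_1=\eps/2,\qquad t_{j+1}=t_j^\sigma.
\]
For small $\eps$ we have $R\ge R_0$, $t_1\le1/R$ and $t_{j+1}\le t_j/2$.

Color the cube $R(p+[0,1)^d)$ by the class of $p$ modulo $3$, and number the colors $1,\dots,3^d$. For the cubes of any one color, the sets $I_Q$ partition $I$. Start from $z_i^{(0)}=\lambda_i$. In round $j$, apply Proposition~\ref{pr:cube} to every cube of color $j$, with $y_i=z_i^{(j-1)}$ and $t=t_j$, and call the resulting points $z_i^{(j)}$. This is legitimate because at every stage the total displacement is at most $2t_1=\eps\le1$.

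Let $z_i$ be the points after the last round. Since $|z_i-z_i^{(j)}|\le2t_{j+1}=2t_j^\sigma$, the final family is $\Gamma$-good for \emph{every} cube, where
\begin{equation}\label{eq:Gamma}
\Gamma=1/t_{3^d+1},\qquad\log\Gamma=\sigma^{3^d}\log\tfrac2\eps=O\Big(\big(\log\log\tfrac1\eps\big)^{3^d}\log\tfrac1\eps\Big).
\end{equation}
Put $\mu=e^{-\tau(R/2)^\theta}$. Then $\log(1/\mu)$ is a positive constant times $(\log\frac1\eps)^2$, so
\begin{equation}\label{eq:small}
R^d\,\Gamma^2\mu\to0\qquad\text{as }\eps\to0.
\end{equation}
Uniformly in $x$ and in $R\ge1$ we have $\sum_Qe^{-w_Q(x)}\le C$. Hence
\begin{equation}\label{eq:tails}
\sum_Qe^{-2w_Q(x)}\le C,\qquad\sum_{Q:\,x\notin\Omega_Q}e^{-2w_Q(x)}\le C\mu.
\end{equation}

\emph{Case (i).} Let $f\in\cH_k$, $b=-w_Q$ and $u=e^bf$. Then $\ip u{k_x^b}=e^{b(x)}f(x)$ for all $x$, so $u\in\cH^b$. Since $b=0$ on $Q$ and $b\le0$ everywhere, \eqref{eq:good1} gives
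\[
\int_Q|f|^2\le2\Gamma^2\sum_{i\in I_Q}|f(z_i)|^2+2\Gamma^2\int_{\R^d\setminus\Omega_Q}|f|^2e^{-2w_Q}.
\]
Summing over $Q$ and using \eqref{eq:tails}, we find
\[
\norm f^2\le2\cdot3^d\,\Gamma^2\sum_i|f(z_i)|^2+C\Gamma^2\mu\norm f^2.
\]
By \eqref{eq:small}, the last term can be absorbed on the left.

\emph{Case (ii).} Let $f=\sum_ic_ik_{z_i}$ be a finite sum and $b=w_Q$. Then
\[
e^{-w_Q}f=\sum_ic_ie^{-w_Q(z_i)}k^b_{z_i}.
\]
We apply \eqref{eq:good2} to the terms with $i\in I_Q$, and the Bessel bound of Lemma~\ref{le:local} to the others. If $\lambda_i\in Q$, then $w_Q(z_i)\le\tau$, and there are at most $CR^d$ such indices. If $i\notin I_Q$, then $\dist(z_i,Q)\ge R-1$, so $z_i\notin\Omega_Q$. Therefore
\[
\sum_{i:\,\lambda_i\in Q}|c_i|^2\le CR^d\,\Gamma^2\Big(\norm{e^{-w_Q}f}^2+\sum_{i:\,z_i\notin\Omega_Q}|c_i|^2e^{-2w_Q(z_i)}\Big).
\]
Summing over $Q$ and using \eqref{eq:tails}, we find
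\[
\sum_i|c_i|^2\le CR^d\,\Gamma^2\Big(\norm f^2+\mu\sum_i|c_i|^2\Big),
\]
and again the last term can be absorbed.

In both cases $\{z_i\}$ has the lower bound $(CR^d\Gamma^2)^{-1}$. By \eqref{eq:Gamma} this exceeds \eqref{eq:bound} for small $\eps$. Finally, every bounded displacement of $\Lambda$ satisfies the same hypothesis as $\Lambda$. So the successful displacements are dense in $\ell^\infty$, and they form an open set by Corollary~\ref{co:open}.
\end{proof}

\section{Converses of the classical density theorems}\label{sec:appl}

\subsection{Gabor systems}

\begin{theorem}\label{thm:gabor}
Let $g\in L^2(\R^n)$ be exponentially localized, and let $\Lambda$ be a relatively separated family in $\R^{2n}$. The following are equivalent:
\begin{enumerate}[(i)]
\item $D^-(\Lambda)>1$;
\item $\gab(g,\Lambda+v)$ is a frame for all $v$ in an open and dense subset of $\ell^\infty(I,\R^{2n})$;
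\item for every $\eps>0$ there is a $v$ with $\norm v_\infty\le\eps$ such that $\gab(g,\Lambda+v)$ is a frame;
\item $\gab(g,\Lambda+v)$ is a frame for some $v\in\ell^\infty(I,\R^{2n})$.
\end{enumerate}
The same equivalences hold with $D^+(\Lambda)<1$ in (i) and with Riesz sequences in place of frames.
\end{theorem}

\begin{proof}
Normalize $\norm g=1$, and let $k$ be the kernel of Proposition~\ref{pr:examples}(i). The transform $\cV_g$ is an isometry and $\ip u{k_\nu}=\cV_g\cV_g^*u(\nu)$. So $\cH_k$ is the range of $\cV_g$, $\norm{k_\nu}=1$, and $D_k^\pm=D^\pm$. A relatively separated family is sampling for $k$ exactly when its Gabor system is a frame, and interpolating exactly when that system is a Riesz sequence. Thus (i) implies (ii) by Theorem~\ref{thm:main}.

Clearly (ii) implies (iii), and (iii) implies (iv). Since $D^\pm(\Lambda+v)=D^\pm(\Lambda)$, statement (iv) implies (i) by \eqref{eq:necessary}. Repeated points are harmless here. A Riesz sequence has none, and deleting repetitions from a frame leaves a frame and does not increase the density.
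\end{proof}

By Baire's theorem, one displacement can serve many windows.

\begin{corollary}
Let $\Lambda$ be relatively separated in $\R^{2n}$ with $D^-(\Lambda)>1$. For all $v$ in a dense $G_\delta$ subset of $\ell^\infty$, the windows $g$ for which $\gab(g,\Lambda+v)$ is a frame form an open and dense subset of $S_0(\R^n)$ containing every Hermite function. The same holds for Riesz sequences if $D^+(\Lambda)<1$.
\end{corollary}

\begin{proof}
The nonzero finite combinations of Hermite functions with coefficients in $\mathbb Q+i\mathbb Q$ are exponentially localized and form a countable dense subset of $S_0$. Intersect the corresponding open and dense sets of Theorem~\ref{thm:gabor}. Openness in $g$ holds because, on a fixed relatively separated family, the Bessel bound of a window $h$ is at most $C\norm h_{S_0}^2$, see \cite{GOR}.
\end{proof}

\begin{example}\label{ex:sharp}
Neither the displacement nor the decay hypothesis can be dropped from Theorem~\ref{thm:gabor}.
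\begin{enumerate}[(a)]
\item Let $g(t)=e^{-\pi|t|^2}$ on $\R^2$. Let $\Lambda$ be the product of $2\Z^2$ in the $(x_1,\omega_1)$-plane and $s\Z^2$ in the $(x_2,\omega_2)$-plane. Its density is $1/(4s^2)$, which can be arbitrarily large. If $\gab(g,\Lambda)$ were a frame, testing on tensor products would give a Gaussian frame on $2\Z^2$, contrary to \eqref{eq:necessary}.
\item For every $\theta<1$ there is a nonzero smooth $g$ supported in $[-1,1]^n$ with $|\hat g(\omega)|\le Ce^{-c|\omega|^\theta}$, see \cite[Sections 1.3 and 1.4]{Ho}. Let $\Lambda=4\Z^n\times s\Z^n$, again of arbitrarily large density. If $\norm v_\infty\le1/2$, all functions in $\gab(g,\Lambda+v)$ vanish outside $4\Z^n+[-3/2,3/2]^n$. So the system is not even complete.
\end{enumerate}
\end{example}

\subsection{Weighted Fock spaces}

Let $\phi$ be as in Proposition~\ref{pr:examples}(ii). A relatively separated $\Lambda$ in $\C^n$ is sampling for $\cF_\phi$ if $\sum_i|f(\lambda_i)|^2e^{-2\phi(\lambda_i)}\asymp\norm{fe^{-\phi}}^2$ on $\cF_\phi$. It is interpolating if $f\mapsto\{f(\lambda_i)e^{-\phi(\lambda_i)}\}$ maps $\cF_\phi$ onto $\ell^2(I)$. Let $D_\phi^\pm$ denote the densities with respect to the measure $K_\phi(z,z)e^{-2\phi(z)}\,dz$. Sharpening Lindholm's theorem \cite{Li}, Gr\"ochenig, Haimi, Ortega-Cerd\`a and Romero \cite{GHOR} proved that sampling sets have $D_\phi^->1$ and interpolating sets have $D_\phi^+<1$.

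\begin{theorem}
A relatively separated family $\Lambda$ in $\C^n$ has arbitrarily small displacements that are sampling for $\cF_\phi$ if, and only if, $D_\phi^-(\Lambda)>1$. It has arbitrarily small displacements that are interpolating for $\cF_\phi$ if, and only if, $D_\phi^+(\Lambda)<1$. In either case the displacements with the property in question form an open and dense subset of $\ell^\infty(I,\C^n)$.
\end{theorem}

\begin{proof}
For the kernel of Proposition~\ref{pr:examples}(ii) we have $\cH_k=e^{-\phi}\cF_\phi$ and $D_k^\pm=D_\phi^\pm$. The two notions of sampling agree. So do the two notions of interpolation, because a bounded operator is onto exactly when its adjoint is bounded below. Sufficiency is therefore Theorem~\ref{thm:main}. Necessity follows from \cite{GHOR}, as in the proof of Theorem~\ref{thm:gabor}.
\end{proof}

\subsection{Band-limited functions}

For a bounded measurable $S\subset\R^d$, let $PW_S$ be the space of $L^2$-functions whose Fourier transform vanishes outside $S$. Landau \cite{La} proved that separated sampling sets for $PW_S$ have $D^-\ge|S|$, and that separated interpolating sets have $D^+\le|S|$.

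\begin{theorem}
Let $\Lambda$ be a relatively separated family in $\R^d$. For all $v$ in a dense $G_\delta$ subset of $\ell^\infty(I,\R^d)$, the family $\Lambda+v$ is
\begin{enumerate}[(i)]
\item sampling for $PW_S$, for every compact $S$ with $|S|<D^-(\Lambda)$, and
\item interpolating for $PW_S$, for every bounded open $S$ with $|S|>D^+(\Lambda)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Consider the countably many pairs $K\subset O$, where $K$ is a nonempty finite union of closed rational boxes and $O$ is a finite union of open rational boxes. For each pair choose a function $\chi$ as in Proposition~\ref{pr:examples}(iii), equal to one on $K$ and supported in $O$. A cutoff in the Gevrey class of order two will do, see \cite[Section 1.4]{Ho}. The corresponding kernel has
\[
|K|\le\norm{k_x}^2=\norm\chi^2\le|O|,\qquad PW_K\subset\cH_k,
\]
and the function $x\mapsto\ip u{k_x}$ lies in $PW_O$ for every $u\in L^2$.

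Apply Theorem~\ref{thm:main}(i) to all pairs with $|O|<D^-(\Lambda)$, and Theorem~\ref{thm:main}(ii) to all pairs with $|K|>D^+(\Lambda)$. Let $v$ belong to all the resulting open and dense sets. If $S$ is as in (i), then $S\subset K$ for a pair of the first kind, so $\Lambda+v$ is sampling for $PW_S$. If $S$ is as in (ii), then $O\subset S$ for a pair of the second kind. For that pair $\{k_{\lambda_i+v_i}\}$ is a Riesz sequence. So every element of $\ell^2(I)$ has the form $\{\ip u{k_{\lambda_i+v_i}}\}$, and is thus interpolated by a function in $PW_S$.
\end{proof}

\appendix
\section{The three kernels}\label{sec:app}

We first transfer decay from the real space to a tube around it.

\begin{lemma}\label{le:tube}
Let $\Psi$ be bounded and holomorphic on $\{\zeta\in\C^d:|\im\zeta|<3\rho\}$. Suppose that $|\Psi(x)|\le Ce^{-c|x|^\theta}$ on $\R^d$, where $0<\theta\le1$. Then $|\Psi(x+is)|\le C'e^{-c|x|^\theta/2}$ for all $x,s\in\R^d$ with $|s|\le\rho$.
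\end{lemma}

\begin{proof}
The function $w\mapsto e^{-w^2}\Psi(x+2ws)$ is bounded on the strip $0\le\im w\le1$, uniformly in $x$ and $s$. For real $w$ its modulus is at most
\[
Ce^{-w^2+c(2\rho|w|)^\theta}e^{-c|x|^\theta}\le C''e^{-c|x|^\theta}.
\]
Apply the three lines theorem at $w=i/2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:examples}]
Continuity of $x\mapsto k_x$ is clear in each case. The operator $u\mapsto\ip u{k_{(\cdot)}}$ is an orthogonal projection in (i) and (ii), and the Fourier multiplier $\chi$ in (iii). So all three kernels are contractive.

(i) We have $\norm{k_\nu}=1$. By Fourier inversion, $g$ extends to a bounded holomorphic function on a tube around $\R^n$. Together with the decay of $g$ on $\R^n$, this shows that
\[
\Psi(x,\omega)=\int_{\R^n}g(t)\,\overline{g(t-\bar x)}\,e^{-2\pi i\omega\cdot t}\,dt
\]
is a bounded holomorphic extension of $\cV_gg$ to a tube around $\R^{2n}$. For real arguments,
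\[
|\cV_gg(x,\omega)|\le\min\Big(\int|g(t)g(t-x)|\,dt,\ \int|\hat g(t)\hat g(t-\omega)|\,dt\Big),
\]
so $\cV_gg$ decays exponentially. In particular $g\in S_0$. By Lemma~\ref{le:tube} there are $c,\rho>0$ with $|\Psi(\zeta)|\le Ce^{-c|\re\zeta|}$ for $|\im\zeta|\le\rho$. Decreasing $\rho$, we may assume that $2\pi\rho\le c/2$.

Let $y,\nu\in\R^{2n}$. The operators $\pi(y+\nu)$ and $\pi(y)\pi(\nu)$ differ by a unimodular factor. Hence
\[
|\ip u{k_{y+\nu}}|=\Big|\int\tilde u(p)\,\ip{\pi(p)g}{\pi(\nu)g}\,dp\Big|,
\]
where $\tilde u$ does not depend on $\nu$ and $|\tilde u(p)|=|u(y+p)|$. With $p=(p_1,p_2)$ and $\nu=(\nu_1,\nu_2)$,
\[
\ip{\pi(p)g}{\pi(\nu)g}=e^{2\pi ip_1\cdot(p_2-\nu_2)}\,\Psi(\nu-p).
\]
The right-hand side is holomorphic in $\nu$. For $\dist(\nu,B_r)<\rho$ its modulus is at most $C_re^{-c|p|/2}$. So the integral defines the required function $F$, and the Cauchy--Schwarz inequality gives the required bound with $\theta=1$ and $a=c/8$.

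(ii) We use three standard facts about weights of this kind, see \cite{De,Li,SV}. First, $|k_z(w)|\le Ce^{-c|z-w|}$. Second, $\inf_z\norm{k_z}>0$. Third, on each ball $B(y,r+2)$ there is a holomorphic function $H$ with $|\phi-\re H|\le C_r$, where $C_r$ does not depend on $y$.

For $u\in L^2$ we have $\ip u{k_z}=f(z)e^{-\phi(z)}$ with $f$ entire. Identify $\R^{2n}$ with $\C^n$ by $(x',x'')\mapsto x'+ix''$, take $\rho_r=1$, and put
\[
F(\zeta',\zeta'')=(fe^{-H})(y+\zeta'+i\zeta''),\qquad(\zeta',\zeta'')\in U_r\subset\C^{2n}.
\]
This is well defined since $|\zeta'+i\zeta''|<r+\sqrt2$. By the third fact, $|F(x)|$ and $|\ip u{k_{y+x}}|$ are comparable on $B_r$. By the third and the first,
\[
\sup_{U_r}|F|\le C_r'\sup_{z\in B(y,r+2)}|\ip u{k_z}|\le C_r''\norm{u\,e^{-c|\cdot-y|/2}}.
\]

(iii) We have $\norm{k_x}=\norm\chi>0$. Since $\chi$ is real, $\ip u{k_x}=(u*\psi)(x)$. The function $\psi$ is entire and bounded on every tube. By Lemma~\ref{le:tube}, $|\psi(\zeta)|\le Ce^{-c|\re\zeta|^{1/2}/2}$ for $|\im\zeta|\le1$. So $F(\zeta)=\int u(y+p)\psi(\zeta-p)\,dp$ has the required properties, with $\theta=1/2$, $a=c/8$ and $\rho_r=1$.
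\end{proof}

\end{document}
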